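# Brownian stationarity and KPZ universality for non-integrable stochastic six-vertex models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drillick and Lin proved a law of large numbers for stochastic six-vertex models with periodic weights, which are in general not integrable. We determine the fluctuations for a class of models with a free parameter at every vertex. The height function has GUE Tracy–Widom fluctuations of order $N^{1/3}$ and converges to the directed landscape. The weights are fixed and need not be close to integrable ones. We deduce this from a general invariance principle: a growth model that satisfies an approximate variational formula, has a Brownian stationary state with a Burke property, and obeys two a priori bounds converges to the directed landscape.

## 1. Results

Write $\mathcal L_{s,t}(x,y)=\mathcal L(x,s;y,t)$ for the directed landscape [DOV]. Let $B$ be a two-sided Brownian motion with $\operatorname{Var}B(x)=2|x|$. Put $(f\diamond K)(y)=\sup_x\,(f(x)+K(x,y))$, and compose two kernels in the same way. The process $t\mapsto f\diamond\mathcal L_{0,t}$ is the KPZ fixed point [MQR]. Let $\mathcal C$ be the space of continuous functions with $f(x)=o(|x|)$ at infinity, normed by $\sup_x|f(x)|/(1+|x|)$.

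### 1.1 The six-vertex model

At each vertex $(i,j)\in\mathbb Z^2$, lines enter from the left and from below, and leave to the right and upwards. Each edge carries at most one line. A lone vertical line goes straight with probability $b_1(i,j)$ and otherwise turns. A lone horizontal line goes straight with probability $b_2(i,j)$ and otherwise turns. Two coins at each vertex make these decisions, independently between vertices. All boundary conditions use the same coins.

Label faces by their south-west corners. In the quadrant with corner face $p$, let a line enter through every edge on the left side and through none on the bottom. Let $H^p(q)$ be the number of lines separating the face $q$ from the bottom side. Then $H=H^{(0,0)}$ is the height function of [DL].

We assume that, for some positive periodic sequences $(\alpha_j)$ and $(\beta_i)$,
$$\frac{1-b_1(i,j)}{1-b_2(i,j)}=\frac{\alpha_j}{\beta_i}>1\quad\text{for all }i,j,\qquad\qquad \sup_{i,j}b_1(i,j)<\frac12. \tag{1}$$
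**The array $b_1$ is otherwise arbitrary.** It may be periodic, aperiodic, or a fixed sample of a random environment. The Yang–Baxter solvable case is the one in which $b_1/b_2$ is constant. As an example, (1) holds for all periodic weights that depend on only one coordinate and satisfy $b_1<\min(b_2,1/2)$ and $b_2<1$.

Let $\Phi(\theta)$ and $\Psi(\theta)$ be the averages over a period of $\log(1+\beta_ie^\theta)$ and $\log(1+\alpha_je^\theta)$. Fix $\theta_0\in\mathbb R$, and evaluate all derivatives below at $\theta_0$. Define $u,v,\gamma$ and a linear function $g$ by
$$u+v=1,\qquad u\Phi''=v\Psi'',\qquad \gamma=\tfrac12(u\Phi'''-v\Psi'''),\qquad g(i,j)=j\Psi'-i\Phi'.$$
The ratio $\Phi'''/\Phi''$ is a weighted average of the numbers $(1-\beta_ie^{\theta_0})/(1+\beta_ie^{\theta_0})$, and likewise for $\Psi$. Hence (1) gives $\gamma>0$.

Let $p_\varepsilon(x,s)$ be a face within bounded distance of the solution $(i,j)$ of
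$$\tfrac12\varepsilon^2(i\Phi''-j\Psi'')=x,\qquad \gamma\varepsilon^3(i+j)=s.$$

**Theorem A.** *Assume (1), and put $p=p_\varepsilon(x,s)$ and $q=p_\varepsilon(y,t)$. As $\varepsilon\to0$,*
$$\varepsilon\,\big(g(q-p)-H^p(q)\big)\longrightarrow\mathcal L(x,s;y,t)$$
*in the sense of finite-dimensional distributions in $(x,s;y,t)$, $s<t$. In particular,*
$$\frac{N g(u,v)-H(\lfloor Nu\rfloor,\lfloor Nv\rfloor)}{(\gamma N)^{1/3}}\Longrightarrow \mathrm{TW}_{\mathrm{GUE}}.$$
*If deterministic initial heights at time $s$, centred and scaled in the same way, converge in $\mathcal C$ to $f$, then the heights at time $t$ converge to $f\diamond\mathcal L_{s,t}$ in finite-dimensional distributions.*

As $\theta_0\to\mp\infty$, $g(u,v)$ tends to the frozen values $0$ and $v-u$. So the theorem covers every direction in the curved part of the limit shape, and it also identifies that shape.

### 1.2 The invariance principle

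Let $\nu_{\delta,\tau}$ be the signed measure on $\mathbb R$ with
$$\int e^{i\lambda z}\,\nu_{\delta,\tau}(dz)=\exp(-\lambda^2\delta-i\lambda^3\tau/3).$$
Fix a function $\omega(r)$ that decays faster than every power of $r$.

**Definition.** A *Burke pair of duration $\tau$* is a pair $(k_0,k_1)$ of random continuous functions, taken up to a common additive constant, such that the following hold for all $x\in\mathbb R$, $e\in\{0,1\}$ and $\delta=r\tau^{2/3}$ with $r\ge1$.

- **(B1)** $k_e-k_e(0)$ has the law of $B$.
- **(B2)** Let $\mathrm{Left}(x,e)$ consist of $k_e-k_e(x)$ on $(-\infty,x]$ and $k_{1-e}-k_e(x)$ on $(-\infty,x-\delta]$. Define $\mathrm{Right}(x,e)$ likewise, using $[x,\infty)$ and $[x+\delta,\infty)$. Their joint law is within $\omega(r)$, in total variation, of the product of its marginals.
- **(B3)** The law of $k_{1-e}(x+\delta)-k_e(x)$ is within $\omega(r)$, in total variation, of $\nu_{\delta,(1-2e)\tau}$.

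Condition (B2) is a locality condition. The cubic term in (B3) expresses that a profile of slope $2\lambda$ grows at speed $\lambda^2$.

For each $\varepsilon$, let $L_{s,t}(x,y)$ be random continuous kernels and let $h_s$ be random elements of $\mathcal C$. Times range over a compact interval $I$, and we suppress $\varepsilon$. Assume the following for all fixed $s<t<t'$ and $x,y$.

- **(H1) Independence.** $L_{s,t}$ is independent of the collection of all kernels and all functions $h$ whose time indices are at most $s$.
- **(H2) Variational formula.** With errors tending to zero in probability,
$$h_t(y)=(h_s\diamond L_{s,t})(y)+o(1),\qquad L_{s,t'}(x,y)\ge(L_{s,t}\diamond L_{t,t'})(x,y)-o(1).$$
- **(H3) Stationarity.** The pairs $(h_s-h_s(0),h_t-h_s(0))$ are tight in $\mathcal C^2$, and every limit point is a Burke pair of duration $t-s$.
- **(H4) Confinement.** For $r\ge1$,
$$\limsup_{\varepsilon\to0} \mathbb P\big(L_{s,t}(z,y)>-|z-y|\text{ for some $z$ with }|z-y|\ge r\big)\le\omega(r).$$
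- **(H5) Short times.** For every $\eta>0$,
$$\lim_{\sigma\downarrow0}\limsup_{\varepsilon\to0}\mathbb P\Big(\inf_{|z-x|\le\sigma}L_{s,s+\sigma}(x,z)<-\eta\Big)=0.$$

**Theorem B.** *Under (H1)–(H5), $L\to\mathcal L$ in finite-dimensional distributions, for times in the interior of $I$. If $f^\varepsilon\to f$ in $\mathcal C$, then $f^\varepsilon\diamond L_{s,t}\to f\diamond\mathcal L_{s,t}$ in finite-dimensional distributions.*

Applied to a constant sequence, this is a characterization of the directed landscape. It assumes neither scale invariance nor translation invariance, and it does not assume KPZ fixed point marginals.

### 1.3 Previous work and scope

For the homogeneous model, Borodin, Corwin and Gorin [BCG] proved Tracy–Widom fluctuations. Aggarwal, Corwin and Hegde [ACH1, ACH2] proved convergence to the directed landscape and the KPZ fixed point. These proofs rest on integrability. For general periodic weights, Drillick and Lin [DL] proved that a limit shape exists.

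For some non-integrable models with product stationary measures, the exponent $1/3$ is known [BKS, LNS], but those methods do not give the limit law. Quastel and Sarkar [QS] obtained the KPZ fixed point for exclusion processes by comparison with TASEP, in a perturbative regime (see [DZ] for the precise scope). Dauvergne and Zhang [DZ] showed how to pass from KPZ fixed point marginals to the landscape. Theorem B supplies those marginals. To my knowledge, both theorems are new, as is the one-point statement in Theorem A for nonconstant $b_1/b_2$.

Several ideas are borrowed. Interpolating in time between two dynamics appears in [QS] and [DZ]. The exponential identity (6) and its use for exit points follow Rains and Emrah–Janjigian–Seppäläinen [EJS]; Landon and Sosoe [LS] used this method for the homogeneous six-vertex model. Lemma 3 uses an inequality version of Gärtner's transform. The main new ingredient is Proposition 1.

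The first condition in (1) provides product stationary measures. The second is used only in Lemma 3. Periodic weights that violate (1) are not treated here.

### 1.4 Results used

**(L1)** [DOV, including Corollary 10.7] The landscape is continuous and translation invariant. It has independent increments and satisfies $\mathcal L_{s,t}\diamond\mathcal L_{t,t'}=\mathcal L_{s,t'}$. The kernel $\mathcal L_{s,t}$ has the same law as its transpose, and $\mathcal L_{0,1}(0,0)\sim\mathrm{TW}_{\mathrm{GUE}}$. On a bounded time interval,
$$\Big|\mathcal L_{s,t}(x,y)+\frac{(x-y)^2}{t-s}\Big|\le K(t-s)^{1/4}\log^2(2+|x|+|y|),$$
where the random variable $K$ has all moments.

**(L2)** [CHH, Theorem 1.1, with scaling and stationarity of the Airy$_2$ process] Fix $\sigma>0$ and $p>1$, and let $s\in[\sigma,1]$. For any event $E$ determined by the increments on $[z-2,z+2]$,
$$\mathbb P(\mathcal L_{0,s}(x,\cdot)\in E)\le C_{p,\sigma}\,\mathbb P(B^\mu\in E)^{1-1/p},$$
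where $B^\mu$ is $B$ with drift $\mu=-2(z-x)/s$.

**(L3)** [DZ, Theorem 1.3 and the remark after it] Let $\mathcal K_{s,t}$ be random operators acting on functions that equal $-\infty$ off a finite set. Times, positions and finite values lie in a countable dense set. Suppose that:

- $\mathcal K_{s,t}f$ has the law of $f\diamond\mathcal L_{s,t}$;
- operators on disjoint time intervals are independent;
- the operators commute with adding constants;
- $f'\le\mathcal K_{s,t}f$ implies $\mathcal K_{t,t'}f'\le\mathcal K_{s,t'}f$.

Then $\mathcal K_{s,t}f=f\diamond\mathcal L_{s,t}$ for a single directed landscape $\mathcal L$.

**(L4)** [ACH2] Consider the homogeneous stochastic six-vertex model with $b_1<b_2$. If its rescaled initial heights converge locally uniformly to a continuous $f$, with a uniform linear bound, then its rescaled heights converge to the KPZ fixed point started from $f$.

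Constants $c,C>0$ may change from line to line. The notations $O(\tau^\infty)$ and $O(r^{-\infty})$ mean smaller than every power.

## 2. Comparing two Burke pairs

When $|\tau|\le\delta^{3/2}$, the density of $\nu_{\delta,\tau}$, rescaled by $\delta^{1/2}$, lies in a bounded set of Schwartz functions. So (B1) and (B3), with $\delta=r\tau^{2/3}$, give
$$\mathbb P\big(|k_1(x)-k_0(x)|>r\tau^{1/3}\big)=O(r^{-\infty}).\tag{2}$$

Fix $x_1,\dots,x_m$, a number $\sigma>0$, and test functions $F\in C_c^\infty(\mathbb R^m)$ and $G\in C_c^\infty(\mathbb R^n)$. Set
$$\Gamma(\mathbf u,\mathbf v)=\int_{\mathbb R}F(\mathbf u+a\mathbf 1)\,G(\mathbf v+a\mathbf 1)\,da.$$
This function is bounded, Lipschitz, and invariant under adding the same constant to all its arguments.

**Proposition 1.** *Let $s\in[\sigma,1]$ and $A_i=\mathcal L_{0,s}(x_i,\cdot)$. For small $\tau$, put $R=\tau^{-0.01}$, $W=[-R,R]$ and $W^+=[-R-1,R+1]$. Given continuous functions $\ell_1,\dots,\ell_n$ on $W$, define*
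$$U(k)_i=\min_{W^+}(k-A_i),\qquad V(k)_j=\max_W(k+\ell_j).$$
*For any two Burke pairs of duration $\tau$ that are independent of $A=(A_i)$, the two values of $\mathbb E\,\Gamma(U(k_0),V(k_1))$ differ by at most $C\tau^{1.1}$. The constant $C$ does not depend on $s$, $\tau$ or the $\ell_j$.*

The expectation reduces to the probability that $k_0$ stays above one barrier while $k_1$ stays below another. If the barriers are separated, only one constraint matters at each place, and the Burke property determines the probability. If they nearly touch, a Brownian path is very unlikely to pass between them.

**Proof.** Put $\delta=\tau^{0.64}$, $\eta=\tau^{0.3}$ and $z_0=-R-2$. Normalize each pair by $k_0(z_0)=0$.

*Step 1: barriers.* By (B1) and (L1), $|U(k_0)_1|\le1/\tau$ with probability $1-O(\tau^\infty)$. So we may restrict the integral defining $\Gamma$ to $|a|\le2/\tau$.

Write
$$F(\mathbf u)=\int\rho(\mathbf c)1_{\mathbf c\le \mathbf u}\,d\mathbf c,\qquad G(\mathbf v)=\int\rho'(\mathbf c')1_{\mathbf v\le \mathbf c'}\,d\mathbf c',$$
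where $\rho=\partial_1\cdots\partial_mF$ and $\rho'=(-1)^n\partial_1\cdots\partial_nG$. Define
$$\varphi=\max_i(c_i+A_i),\qquad\psi=\min_j(c_j'-\ell_j),$$
$$E=\{k_0+a\ge\varphi\text{ on }W^+,\ \ k_1+a\le\psi\text{ on }W\}.$$
Then
$$\mathbb E\,\Gamma(U(k_0),V(k_1))=\int_{|a|\le2/\tau}\rho(\mathbf c)\rho'(\mathbf c')\,\mathbb P(E)\,da\,d\mathbf c\,d\mathbf c'+O(\tau^\infty).\tag{3}$$

We use two regularity events. In both, $z,z'$ range over points of $[-R-2,R+2]$ with $|z-z'|\le2\delta$.

- $\mathcal G$ is the event that $|A_i(z)-A_i(z')|\le\eta/10$ for all $i$.
- $\mathcal R$ is the event that $|k_e(z)-k_{e'}(z')|\le\eta/10$ for all $e,e'$.

Both have probability $1-O(\tau^\infty)$, by (L2), (B1), (2) and a union bound over a grid of mesh $\delta$. Their complements are therefore negligible in (3). We split $\mathbb P(E)$ according to the event $S=\{\psi\ge\varphi+\eta\text{ on }W\}$, which is determined by $A$.

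*Step 2: separated barriers.* Fix $a,\mathbf c,\mathbf c'$, and condition on a value of $A$ in $S\cap\mathcal G$. Let $z_l=z_0+l\delta$, up to the first grid point beyond $R+1$. We explore the pair from left to right, switching between its two layers. Put $e_0=0$ and
$$e_{l+1}=\begin{cases}0&\text{if }k_{e_l}(z_l)+a\le\varphi(z_l)+\eta/2,\\1&\text{otherwise.}\end{cases}$$
If $e_{l+1}=e_l$, let $Z_l$ be the path $k_{e_l}-k_{e_l}(z_l)$ on $[z_l,z_{l+1}]$. Otherwise let $Z_l$ be the number $k_{e_{l+1}}(z_{l+1})-k_{e_l}(z_l)$. Thus $e_{l+1}$ is a function of $Z_0,\dots,Z_{l-1}$.

Let $E^*$ be the event that the constraint on $k_0$ holds in all cells with $e_l=e_{l+1}=0$, and the constraint on $k_1$ holds in all cells with $e_l=e_{l+1}=1$. This event is determined by the record $(Z_l)$.

On $\mathcal R$ we have $E=E^*$. Indeed, the first cell does not meet $W^+$, and on any later cell the omitted constraints hold automatically:

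- If $e_l$ or $e_{l+1}$ equals $1$, then $k_0+a\ge\varphi+\eta/2-\eta/5$ on the cell.
- If $e_l$ or $e_{l+1}$ equals $0$, then $k_1+a\le\varphi+\eta/2+\eta/5$ on the cell, and this is below $\psi$ on $W$.

The event $\{e_l=e,\,e_{l+1}=e'\}$ is determined by $\mathrm{Left}(z_l,e)$. On this event, so are $Z_0,\dots,Z_{l-1}$, whereas $Z_l$ is a fixed function of $\mathrm{Right}(z_l,e)$. By (B2), we may sample this function independently of the earlier record, at a cost $C\omega(\delta\tau^{-2/3})$ in total variation. By (B1) and (B3), its law is the same for the two pairs up to an error of the same size.

There are $O(R/\delta)$ cells, and $\delta\tau^{-2/3}$ is a negative power of $\tau$. So the laws of the two records differ by $O(\tau^\infty)$. The contributions of $S$ to (3) therefore agree up to $O(\tau^\infty)$.

*Step 3: nearly touching barriers.* We show that $S^c$ contributes $O(\tau^{1.1})$ for each pair. Write $k=k_0$ and
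$$M_1=\max_{W^+}(\varphi-k),\qquad M_2=\max_W(k-\psi).$$
On $E\cap\mathcal R\cap S^c$ we have $M_1\le a\le\eta-M_2$. There is also a point $z\in W$ with $(\varphi-k)(z)+(k-\psi)(z)>-\eta$. Hence $|M_1+M_2|\le\eta$, and the following event occurs:
$$T=\{\text{some }z\in W\text{ has }(\varphi-k)(z)\ge M_1-2\eta\text{ and }(k-\psi)(z)\ge M_2-2\eta\}.$$
The event $T$ does not depend on $a$. Replacing $\mathbf c$ by $\mathbf c+b\mathbf 1$ leaves $T$ unchanged and adds $b$ to $M_1$. So each of $a$ and $b$ is confined to an interval of length $2\eta$. Integrating over them first bounds the contribution of $S^c$ by
$$C\eta^2\sup_{\mathbf c,\mathbf c'}\mathbb P(T)+O(\tau^\infty).\tag{4}$$

Divide $W$ into intervals $J=[z^-,z^+]$ with lengths in $[\eta^2,2\eta^2]$. Define
$$N_J=\{\max_J(k-\psi)\ge M_2-2\eta\},$$
$$N'_{J,i}=\{(A_i-k)(z^\pm\pm w)\le(A_i-k)(z^\pm)+\eta R\ \text{ for both signs and all }w\in[0,1]\}.$$
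With probability $1-O(\tau^\infty)$, every $A_i-k$ oscillates by at most $\eta R/2$ on every $J$. In that case $T$ implies $N_J\cap N'_{J,i}$ for some $J$ and $i$: take $J$ containing $z$, and $i$ attaining the maximum in $\varphi(z)$. We make three estimates, valid for any $p>1$.

(i) A Brownian motion with drift $O(R)$ stays below $\eta R$ for unit time with probability $O(\eta R^2)$. Applying this on both sides of $J$ and using (L2),
$$\mathbb P(N'_{J,i})\le C_p(\eta^2R^4)^{1-1/p}.$$

(ii) Let $\tilde k=k-k(z^-)$ to the left of $J$ and $\tilde k=k-k(z^+)$ to the right of $J$. This Gaussian process has nonnegative covariances, so it is positively associated [P]. Condition on $A$ and on the increments of $k$ inside $J$. Then $N_J$ is decreasing in $\tilde k$ and $N'_{J,i}$ is increasing in $\tilde k$. Moreover, $N_J$ does not involve $A$, and $N'_{J,i}$ does not involve the increments inside $J$. Therefore
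$$\mathbb P(N_J\cap N'_{J,i})\le\mathbb P(N_J)\,\mathbb P(N'_{J,i}).$$

(iii) Let $J^+$ be the $\eta^2$-neighbourhood of $J$. Let $f_J$ equal $3\eta$ on $J$, vanish off $J^+$, and be linear in between. Its Cameron–Martin norm is bounded by an absolute constant. On $N_J$, all maximizers of $k+f_J-\psi$ over $W$ lie in $J^+$. The Cameron–Martin formula and Hölder's inequality give
$$\mathbb P(N_J)\le C_p\,\mathbb P(\text{all maximizers of }k-\psi\text{ lie in }J^+)^{1-1/p}.$$
The intervals $J^+$ have bounded overlap, so the probabilities on the right have bounded sum. Hölder's inequality then gives
$$\sum_J\mathbb P(N_J)\le C_p(R/\eta^2)^{1/p}.$$

By (i)–(iii), the main term in (4) is at most $C_p\,\eta^2(\eta^2R^4)^{1-1/p}(R/\eta^2)^{1/p}$. Since $\eta^4R^4=\tau^{1.16}$, this is $O(\tau^{1.1})$ for large $p$. ∎

## 3. Proof of Theorem B

The following lemma is proved in Section 5, without using Theorem B. We enlarge $\omega$ if necessary.

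**Lemma 2.** *If $B$ is independent of $\mathcal L$, then $(B,B\diamond\mathcal L_{s,t})$ is a Burke pair of duration $t-s$.*

Together with (L1), this shows that $\mathcal L$, with $h$ started from $B$, satisfies (H1)–(H4). The definition of a Burke pair is invariant under $(k_0,k_1)\mapsto(-k_1,-k_0)$. By the transposition symmetry in (L1),
$$\Big(\inf_w\big(B(w)-\mathcal L_{s,t}(\cdot,w)\big),\ B\Big)\quad\text{is also a Burke pair of duration }t-s.\tag{5}$$

To lighten notation, Steps 1–3 are written for the time interval $[0,1]$. Fix $\mathbf y=(y_1,\dots,y_n)$.

**Step 1: the stationary process.** Take a landscape $\mathcal L$ independent of everything else, and define
$$U_s(k)_i=\inf_z\big(k(z)-\mathcal L_{0,s}(x_i,z)\big),\qquad U_0(k)_i=k(x_i),$$
$$Q(s)=\mathbb E\,\Gamma\big(U_s(h_s),h_1(\mathbf y)\big).$$
We claim that, for $\sigma\le s<t=s+\tau\le1-\sigma$,
$$\limsup_{\varepsilon\to0}|Q(s)-Q(t)|\le C_\sigma\tau^{1.1}.$$

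By (H2), in both $Q(s)$ and $Q(t)$ we may replace $h_1(y_j)$ by $(h_t\diamond L_{t,1})(y_j)$. This supremum may be restricted to $W$, at a limiting cost $O(\tau^\infty)$. Indeed, outside an event of that probability, (2) shows that the full supremum exceeds $h_t(y_j)-R/4$, while (B1) and (H4) show that the terms with $z\notin W$ are below $h_t(y_j)-R/3$. So the second argument of $\Gamma$ becomes $V(h_t)$, with $\ell_j=L_{t,1}(\cdot,y_j)$.

Pass to a subsequence along which $(h_s,h_t)$, modulo constants, converges to a Burke pair $(k_0,k_1)$. The pair $(h_s,h_t)$ is independent of $(\mathcal L,L_{t,1})$. The maps $U_s$ and $U_t$ are almost surely continuous on $\mathcal C$, and $V$ is Lipschitz uniformly in the $\ell_j$. We may therefore replace $(h_s,h_t)$ by $(k_0,k_1)$, taken independent of $(\mathcal L,L_{t,1})$, at a cost $o(1)$.

By the composition law, $U_t(k_1)=U_s(k_0')$, where
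$$k_0'=\inf_w\big(k_1(w)-\mathcal L_{s,t}(\cdot,w)\big).$$
By (5), $(k_0',k_1)$ is a Burke pair, and it is independent of $(\mathcal L_{0,s},L_{t,1})$. By (B1) and (L1), the infima defining $U_s(k_0)$ and $U_s(k_0')$ may be restricted to $W^+$ at a cost $O(\tau^\infty)$. Proposition 1, applied conditionally on $L_{t,1}$, proves the claim.

Sum the claim over a partition of $[\sigma,1-\sigma]$ into intervals of length $\tau$, and let $\tau\to0$. This gives $Q(\sigma)-Q(1-\sigma)\to0$ as $\varepsilon\to0$. The two end intervals are controlled by (2) and (L1), and we obtain
$$\lim_{\sigma\to0}\limsup_{\varepsilon\to0}\big|Q(0)-\mathbb E\,\Gamma(U_{1-\sigma}(B),B(\mathbf y))\big|=0.$$
The second term does not involve $L$, and the same statement holds when $L$ is itself a landscape. Hence
$$\mathbb E\,\Gamma(h_0(\mathbf x),h_1(\mathbf y))\to\mathbb E\,\Gamma\big(B(\mathbf x),(B\diamond\mathcal L_{0,1})(\mathbf y)\big).$$
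Since $F$ and $G$ are arbitrary, the laws of these vectors, shifted by a Lebesgue-distributed constant, converge vaguely. Taking $x_1=0$ and using tightness, we conclude that in $\mathcal C\times\mathbb R^n$,
$$\big(h_0-h_0(0),\ h_1(\mathbf y)-h_0(0)\big)\Longrightarrow\big(B,\ (B\diamond\mathcal L_{0,1})(\mathbf y)\big).$$

**Step 2: deterministic initial data.** Put $\Theta^\varepsilon(f)=\mathbb E\,G((f\diamond L_{0,1})(\mathbf y))$, and define $\Theta$ in the same way from $\mathcal L$. Fix $f\in\mathcal C$; we may assume $f(0)=0$.

Let $R$ be large and let $\|f'-f\|\le b\le1/4$. Outside the event in (H4), the terms with $|z|>R$ in $f'\diamond L_{0,1}$ are below $-R/2$. They do not affect the value of $G$, which has compact support. Thus
$$\limsup_{\varepsilon\to0}\ \sup_{\|f'-f\|\le b}|\Theta^\varepsilon(f')-\Theta^\varepsilon(f)|\le Cb(1+R)+C\omega(R/2).$$
The same bound holds for $\Theta$.

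Let $\chi\ge0$ be bounded and continuous on $\mathcal C$, supported in this ball, and positive at $f$. Then $\mathbb E\chi(B)>0$. Write $\hat h=h_0-h_0(0)$. By (H1), (H2) and Step 1,
$$\mathbb E[\chi(\hat h)\Theta^\varepsilon(\hat h)]\to\mathbb E[\chi(B)\Theta(B)].$$
Divide by $\mathbb E\chi(B)$, and let $b\to0$ and then $R\to\infty$. We get $\Theta^\varepsilon(f^\varepsilon)\to\Theta(f)$ whenever $f^\varepsilon\to f$. This proves the second assertion of the theorem.

**Step 3: point sources.** Fix real numbers $c_i,d_j$, and let
$$Y^\varepsilon=\max_{i,j}\big(c_i+L_{0,1}(x_i,y_j)+d_j\big).$$
Let $Y$ be the same quantity for $\mathcal L$. Put $f_K(z)=\max\big(-K,\max_i(c_i-K|z-x_i|)\big)$.

We have $Y^\varepsilon\le\max_j((f_K\diamond L_{0,1})(y_j)+d_j)$. By Step 2, the right side converges in law to $Y$ as $\varepsilon\to0$ and then $K\to\infty$.

For the reverse bound, fix $\eta>0$. By (H2) and (H5), with limiting probability close to one when $\sigma$ is small,
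$$Y^\varepsilon\ge\max_{i,j}\ \sup_{|z-x_i|\le\sigma}\big(c_i+L_{\sigma,1}(z,y_j)+d_j\big)-\eta.$$
By Step 2 with $f=0$, the variables $\sup_zL_{\sigma,1}(z,y_j)$ are tight. Hence, with limiting probability close to one when $K$ is large, the right side is at least
$$\max_j\big((f_K\diamond L_{\sigma,1})(y_j)+d_j\big)-\eta.$$
The limit in law of this expression dominates $\max_{i,j}(c_i+\mathcal L_{\sigma,1}(x_i,y_j)+d_j)-\eta$. Letting $\sigma\to0$ and then $\eta\to0$ proves $Y^\varepsilon\Rightarrow Y$.

Since the $d_j$ are arbitrary, the process $y\mapsto\max_i(c_i+L_{0,1}(x_i,y))$ converges in finite-dimensional distributions to its landscape counterpart.

**Step 4: the joint law.** Choose a countable dense additive subgroup of $\mathbb R$ containing all coordinates of interest. By Step 3, the values of $L$ at arguments in this set are tight. Let $\mathcal M$ be a subsequential limit.

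Again by Step 3, each $\mathcal M_{s,t}(x,\cdot)$ extends continuously to $\mathbb R$, and the operators $\mathcal K_{s,t}f=f\diamond\mathcal M_{s,t}$ have the marginals required in (L3). Independence follows from (H1). The order condition follows from the inequality in (H2). The operators clearly commute with constants. So $\mathcal M$ is a directed landscape. ∎

## 4. Estimates for the six-vertex model

We absorb $e^{\theta_0}$ into $\alpha$ and $\beta$, so that $\theta_0=0$. All estimates in this section are uniform in the location in the lattice, and over the original $\theta_0$ in compact sets.

### 4.1 Heights and the variational formula

The *slice* $\Sigma_n$ consists of the faces $(i,j)$ with $i+j\in\{n-1,n\}$, ordered from left to right by $i-j$. We use the height $h=-H$. It increases by one across each occupied edge as we move rightwards along a slice.

To pass to the next slice, every second face $(i-1,j-1)$ is replaced by $(i,j)$, using the coins at vertex $(i,j)$. A *solution* is a height function evolved in this way from data that are independent of the later coins. Below, $\Sigma_0$ stands for an arbitrary starting slice.

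Each vertex update preserves inclusion of the sets of occupied edges. If two solutions are ordered in this sense, their difference is monotone along slices. Each new value of the difference then lies between its values at the two neighbouring faces. Consequently:

**(O)** For two solutions with ordered occupations, the range of their difference is constant in time. In particular, an initial inequality between their heights persists.

For $p\in\Sigma_0$, define two modifications of a solution $h$, both keeping the value $h(p)$:

- $h^{\le p}$ is obtained by emptying all initial edges to the right of $p$;
- $h^{\ge p}$ is obtained by filling all initial edges to the left of $p$.

On $\Sigma_0$ we have $h=\max(h^{\le p},h^{\ge p})$. Making both modifications gives $h(p)+D(p,\cdot)$, where $D(p,\cdot)$ is the step solution. It equals $-H^p$ in the quadrant of $p$. By (O), $D$ is Lipschitz in both arguments, and
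$$h\ \ge\ h^{\le p},\,h^{\ge p}\ \ge\ h(p)+D(p,\cdot).$$
In particular, $D(p,q)\ge D(p,z)+D(z,q)$ for $z$ on an intermediate slice. This is the superadditivity used in [DL].

**Lemma 3.** *Fix a solution $h$, a face $p\in\Sigma_0$, a later slice, and $M\ge0$. With probability at least $1-Ce^{-cM}$, the following hold throughout that slice:*

- *$h\le\max(h^{\le p},h^{\ge p})+M$;*
- *$h=\max(h^{\le p},h^{\ge p})$ wherever $|h^{\ge p}-h^{\le p}|\ge M$.*

**Proof.** Condition on the initial data. Along each slice, $w=h^{\ge p}-h^{\le p}$ has increments $0$ or $1$. The occupations of $h$ lie between those of the other two solutions. Hence
$$2h-h^{\le p}-h^{\ge p}=\zeta(w)$$
for a function $\zeta$ on the range of $w$ with increments $\pm1$. Initially $\zeta(k)=|k|$, and at all times $\zeta(k)\ge|k|$.

The value $\zeta(k)$ can change only at a vertex where both inputs are occupied for $h^{\ge p}$ and empty for $h^{\le p}$, with $w=k$ on the face between the inputs. At such a vertex, a local minimum of $\zeta$ rises by $2$ with probability $b_1$, and a local maximum falls by $2$ with probability $b_2$. Neither $h^{\le p}$ nor $h^{\ge p}$ uses the coins at these vertices. So these probabilities are unchanged if we condition on the entire evolution of those two solutions.

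By (1), $b_2-b_1=(1-b_1)(1-\beta_i/\alpha_j)$ is bounded below. We can therefore choose $\lambda>1$ with $\lambda^2b_1\le b_2$ and $(1+\lambda^2)b_1\le1$ at every vertex. Let $m(k)$ be the conditional mean of $\lambda^{\zeta(k)}$. An update at $k$ satisfies
$$m_{\rm new}(k)\le\big(1-(1+\lambda^2)b_1\big)m(k)+\lambda b_1\big(m(k-1)+m(k+1)\big).$$
To check this, fix $\zeta$. There is equality on a slope and at a local minimum. At a local maximum, the inequality reduces to $\lambda^2b_1\le b_2$.

The coefficients on the right are nonnegative, and the right side preserves the function $\lambda^k+\lambda^{-k}$. So $m(k)\le\lambda^k+\lambda^{-k}$ at all times. Equivalently,
$$\mathbb E\big[\lambda^{\zeta(k)-|k|}-1\big]\le\lambda^{-2|k|}.$$
Hence $\mathbb P(\zeta(k)-|k|\ge2l)\le C\lambda^{-2|k|-2l}$ for $l\ge1$. Since $\zeta(w)-|w|=2(h-\max(h^{\le p},h^{\ge p}))$, summing over $k$ proves both claims. ∎

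**Corollary 4.** *Let $h$ be a solution and $q\in\Sigma_n$, with $n\le N$. With probability $1-O(N^{-\infty})$,*
$$0\le h(q)-\max_{p\in\Sigma_0}\big(h(p)+D(p,q)\big)\le\log^3N.$$

**Proof.** For an interval $[a,b]\subset\Sigma_0$, let $h^{[a,b]}$ be obtained by filling the initial edges to the left of $a$ and emptying those to the right of $b$. The value $h(q)$ depends only on an interval of length $O(n)$, so $h(q)=h^{[a,b]}(q)$ for that interval.

Split the interval at its midpoint $z$. Lemma 3 compares $h^{[a,b]}$ with $\max(h^{[a,z]},h^{[z,b]})$. Repeat until each interval contains one edge; the corresponding solutions have the form $h(p)+D(p,\cdot)$. There are $O(\log N)$ levels and $O(N)$ splittings. Take $M=\log^{3/2}N$ in each. ∎

### 4.2 Stationary solutions

Occupy the edges of a slice independently, with odds $\alpha_je^\theta$ for horizontal edges in row $j$ and $\beta_ie^\theta$ for vertical edges in column $i$. By (1), $\alpha_j(1-b_2)=\beta_i(1-b_1)$. This is detailed balance for each vertex update.

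We thus obtain a stationary configuration on $\mathbb Z^2$ with parameter $\theta$. The edges crossed by any down-right path of faces are independent, with the above odds. Detailed balance also shows that rotating this configuration by $180^\circ$ gives the stationary configuration for the rotated weights, which again satisfy (1).

With oriented sums, put
$$\Lambda_\theta(i,j)=\sum_{i'=1}^i\log(1+\beta_{i'}e^\theta)-\sum_{j'=1}^j\log(1+\alpha_{j'}e^\theta).$$
Primes denote derivatives in $\theta$. Height differences in the stationary configuration have the corresponding differences of $\Lambda'_\theta$ as their means. Define
$$\xi=\tfrac12\Lambda_0'',\qquad\bar h=h-\Lambda_0',\qquad\bar D(p,q)=D(p,q)-\Lambda_0'(q)+\Lambda_0'(p).$$
The coordinate $\xi$ increases along slices, with steps between $c$ and $C$.

For $p\in\Sigma_0$ and $q\in\Sigma_n$, with $n\ge1$, write
$$d=\xi(q)-\xi(p),\qquad\Delta(\theta)=\Lambda_\theta(q)-\Lambda_\theta(p).$$
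Periodicity gives $q-p=n(u,v)+O(|d|+1)$. Therefore
$$\Delta''(0)=2d,\qquad\Delta'''(0)=2\gamma n+O(|d|+1),$$
and $\Delta'''$ and $\Delta''''$ are $O(n+|d|)$ for complex $|\theta|\le1$.

Let $h^{\theta_1,\theta_2}$ be the solution that vanishes at $p$ and has parameter $\theta_1$ to the left of $p$ and $\theta_2$ to the right. We couple these initial occupations monotonically, and allow the parameters $\pm\infty$. For finite parameters,
$$\mathbb E\exp\big((\theta_1-\theta_2)h^{\theta_1,\theta_2}(q)\big)=\exp\big(\Delta(\theta_1)-\Delta(\theta_2)\big).\tag{6}$$
To see this, take $p'\in\Sigma_0$ so far to the left that a down-right path joins $p'$ to $q$. In the stationary model with parameter $\theta_2$, the means of $e^{(\theta_1-\theta_2)(h(q)-h(p'))}$ and $e^{(\theta_1-\theta_2)(h(p)-h(p'))}$ are explicit products. Their ratio is the right side of (6). Tilting by the second exponential changes the parameter between $p'$ and $p$ to $\theta_1$, so the ratio is also the left side.

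In the rest of this subsection, $h$ is stationary with parameter $0$. When $h(p)=0$, (O) gives $h^{\ge p}\le h^{\theta,0}$ and $h^{\le p}\le h^{0,-\theta}$. So for $0<\theta\le1$,
$$\begin{aligned}\mathbb E\,e^{\theta(\bar h^{\ge p}(q)-\bar h(p))}&\le e^{\theta^2d+C\theta^3(n+|d|)},\\ \mathbb E\,e^{\theta(\bar h^{\le p}(q)-\bar h(p))}&\le e^{-\theta^2d+C\theta^3(n+|d|)}.\end{aligned}\tag{7}$$

**Lemma 5.** $\ \mathbb E|\bar h(q)-\bar h(p)|\le C(n^{1/3}+|d|^{1/2})$.

**Proof.** Along a slice, $\bar h$ is a centred random walk, so we may assume $|d|\le C$. Lemma 3 and (7), with $\theta=n^{-1/3}$, bound the mean of the positive part by $Cn^{1/3}$. The mean of $\bar h(q)-\bar h(p)$ is zero. ∎

**Lemma 6.** *Let $r\ge1$. With probability at least $1-Ce^{-cr^3}$, we have $h=h^{\le p}$ at all faces of $\Sigma_n$ with $\xi\le\xi(p)-rn^{2/3}$. If $r\le n^{1/3}$, then on the same event $h^{\ge p}\le h-cn^{1/3}$ at those faces. The mirror statements hold on the right.*

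**Proof.** Normalize $h(p)=0$, and let $q$ be the rightmost of these faces. If $|d|\ge C_0n$ for a large constant $C_0$, these faces do not depend on the data to the right of $p$. The first claim is then immediate, and the case does not arise for the second.

Otherwise put $\theta=c_0|d|/n$. Choose $c_0$ so small that $\theta\le1/2$ and $\Delta''\le-|d|$ on $[0,2\theta]$. Let $Y=h^{0,\theta}(q)-h^{2\theta,\theta}(q)$. By Cauchy–Schwarz and (6),
$$\mathbb E\,e^{-\theta Y/2}\le\exp\Big(\tfrac12\big(\Delta(0)-2\Delta(\theta)+\Delta(2\theta)\big)\Big)\le e^{-\theta^2|d|/2}.$$
Put $M=\theta|d|/4$. Then $Y>2M$ except with probability $e^{-\theta^2|d|/4}\le e^{-cr^3}$. Note that $M\ge cr^3$ and $M\ge cn^{1/3}$.

By (O), $h^{\ge p}\le h^{\infty,\theta}\le h^{2\theta,\theta}$. By Lemma 3, except with probability $Ce^{-cM}$,
$$h^{0,\theta}(q)\le\max\big(h^{\le p}(q),h^{\infty,\theta}(q)\big)+M.$$
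Together with $Y>2M$, this forces $h^{\le p}(q)>h^{\ge p}(q)+M$. The difference $h^{\le p}-h^{\ge p}$ is monotone along the slice, so the same inequality holds at every face to the left of $q$. The second part of Lemma 3, applied to $h$, finishes the proof.

For the mirror statements, use $Y=h^{-\theta,0}(q)-h^{-\theta,-2\theta}(q)$. ∎

**Lemma 7.** *Let $r\ge1$. Resample the initial edges to the right of $p$, and all coins at vertices with $\xi>\xi(p)$, keeping $h(p)$ fixed. With probability at least $1-Ce^{-cr^3}$, the heights on $\Sigma_n$ are unchanged at all faces with $\xi\le\xi(p)-Crn^{2/3}$. The mirror statement also holds.*

**Proof.** Suppose two stationary solutions agree up to a face $z$ on some slice, and use the same coins afterwards. They have the same modification $h^{\le z}$. By Lemma 6, after $n$ more steps they agree where $\xi\le\xi(z)-rn^{2/3}$, except with probability $Ce^{-cr^3}$. This handles the resampling of the initial edges.

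Now resample only the coins with $\xi>\xi_*$, for $n$ steps. Let $\pi(n,a)$ be the supremum, over $\xi_*$ and the starting slice, of the probability that some final height with $\xi\le\xi_*-a$ changes. Then $\pi(1,0)=0$.

Introduce a third solution that uses the old coins for the first half of the steps and the new coins for the second half. All three solutions are stationary. Compare the third with each of the other two, using the preceding paragraph. This gives
$$\pi(n,a+Crn^{2/3})\le\pi(\lfloor n/2\rfloor,a)+\pi(\lceil n/2\rceil,a)+Ce^{-cr^3}.$$
Iterate, using $r2^{k/3}$ in place of $r$ at depth $k$. The accumulated distance is at most $Crn^{2/3}\sum_k2^{-k/3}$. The accumulated probability is at most $C\sum_k2^ke^{-c2^kr^3}\le Ce^{-cr^3}$. ∎

**Lemma 8.** *Let $|d|=rn^{2/3}$ with $r\ge1$, and let $\pm$ be the sign of $d$. For real $|\theta|\le1$ with $\theta^2|d|\le cr^3$,*
$$\Big|\mathbb E\,e^{i\theta(h(q)-h(p))}-\exp\big(\pm(\Delta(\pm i\theta)-\Delta(0))\big)\Big|\le Ce^{-cr^3}.$$

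**Proof.** Suppose $d>0$. Let $p_k$ be the rightmost face of $\Sigma_0$ with $\xi(p_k)\le\xi(q)-kd$, so that $p_1=p$. Put
$$\chi_k=\frac{\mathbb E\,e^{i\theta(h(q)-h(p_k))}}{\mathbb E\,e^{i\theta(h(p)-h(p_k))}}.$$
The denominator has modulus at least $e^{-C\theta^2kd}$.

By Lemma 6, $h(q)-h(p_k)$ equals $h^{\ge p_k}(q)-h(p_k)$ except with probability $Ce^{-ck^3r^3}$. The latter variable is independent of $h(p_k)-h(p_{k+1})$. Hence
$$|\chi_{k+1}-\chi_k|\le C\exp(-ck^3r^3+C\theta^2kd).$$
These bounds sum to at most $Ce^{-cr^3}$ when $\theta^2d/r^3$ is small enough. For large $k$, a down-right path joins $p_k$ to $q$, and then $\chi_k=\exp(\Delta(i\theta)-\Delta(0))$ exactly.

For $d<0$, move $p_k$ to the right and use $h^{\le p_k}$. ∎

### 4.3 A lower bound for the step solution

**Lemma 9.** *Fix a large $K$. For all sufficiently large $N$, with probability at least $1-C/K^2$,*
$$\bar D(p,q)\ge-CK^2N^{1/3}\quad\text{for all }q\in\Sigma_N\text{ with }|\xi(q)-\xi(p)|\le KN^{2/3}.$$

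**Proof.** Put
$$n_k=\lfloor N2^{-k}\rfloor,\qquad K_k=K2^{k/12},\qquad w_k=K_kn_k^{2/3},$$
and stop at the first index $k_*$ with $n_{k_*}\le N^{1/4}$. Let $W_k$ be the set of faces of $\Sigma_{n_k}$ with $|\xi-\xi(p)|\le w_k$. Uniformly for $k\le k_*$, we have $K_k\le CKN^{1/16}=o(n_k^{1/3})$. Also $w_k\le2w_{k+1}$.

We claim that, with probability at least $1-C/K_k^2$, every $q\in W_k$ has some $z\in W_{k+1}$ with
$$\bar D(z,q)\ge-CK_k^2n_k^{1/3}.\tag{8}$$

Divide $W_k$ into $16$ pieces of $\xi$-length at most $w_{k+1}/4$. Fix a piece and a face $q_0$ in it. Let $z_0$ be a central face of $W_{k+1}$, and put $n=n_k-n_{k+1}$.

For the pair $(z_0,q_0)$ we have $\Delta''(0)=O(w_k)=o(n)$, and $\Delta'''\ge\gamma n$ near $0$. So $\Delta''(\theta)=0$ for some $\theta=O(w_k/n)$. Let $h$ be stationary with this parameter. We apply the preceding lemmas to $h$ between the two slices, using the coordinate $\Lambda_\theta''/2$. In this coordinate $z_0$ and $q_0$ are aligned, and distances along slices change only by a factor $1+o(1)$.

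Apply Lemma 6 at both ends of $W_{k+1}$, with $r$ of order $K_k$. Except with probability $Ce^{-cK_k^3}$, all $q$ in the piece and all $z\in\Sigma_{n_{k+1}}\setminus W_{k+1}$ satisfy
$$h(z)+D(z,q)\le h(q)-cn^{1/3}.$$
Since $n^{1/3}\gg\log^3N$, Corollary 4 then provides, for each $q$ in the piece, a face $z\in W_{k+1}$ with
$$D(z,q)\ge h(q)-h(z)-\log^3N.$$

Next use Lemma 5 for $(z_0,q_0)$, and Kolmogorov's inequality along the two slices. Except with probability $C/K_k^2$, all these differences $h(q)-h(z)$ are within $K_k^2n^{1/3}$ of their means. The means $\Lambda'_\theta(q)-\Lambda'_\theta(z)$ differ from $\Lambda'_0(q)-\Lambda'_0(z)$ by
$$O(|\theta|w_k+\theta^2n)=O(K_k^2n^{1/3}).$$
This proves (8).

For $z\in W_{k_*}$ we have the trivial bound $|\bar D(p,z)|\le CN^{1/4}$. Chain (8) using superadditivity. The lemma follows because $\sum_kK_k^2n_k^{1/3}\le CK^2N^{1/3}$ and $\sum_kK_k^{-2}\le C/K^2$. ∎

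## 5. Proofs of Theorem A and Lemma 2

Assign to time $s$ the slice with index $\lfloor s/(\gamma\varepsilon^3)\rfloor$, and give a face $p$ on it the position $x=\varepsilon^2\xi(p)$. Define
$$L_{s,t}(x,y)=\varepsilon\bar D(p,q),\qquad h_s(x)=\varepsilon\bar h(p),$$
interpolating linearly in each spatial variable. Here $h$ is stationary with parameter $0$, normalized on the first slice of the time interval $I$. By periodicity and the Lipschitz property of $D$, the kernel $L$ differs by $O(\varepsilon)$ from the quantity in Theorem A. We check the hypotheses of Theorem B.

**(H1) and (H2).** The kernel $L_{s,t}$ uses only the coins between its two slices, which gives (H1). Corollary 4 and superadditivity give (H2).

**(H3).** The function $h_s$ is a centred walk with independent steps of size at most $\varepsilon$. The variance of each step is twice its spatial length. By Donsker's theorem, and Kolmogorov's inequality on dyadic intervals, $h_s-h_s(0)\Rightarrow B$ in $\mathcal C$. Lemma 5 gives tightness of $h_t(0)-h_s(0)$. Let $(k_0,k_1)$ be a limit point, and put $\tau=t-s$. Then (B1) holds.

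For (B2) with $e=0$, let $p$ be the face nearest to $x$. Split the initial edges and the coins into two independent families, to the left and to the right of $\xi(p)$. By Lemma 7, except with probability $Ce^{-cr^3}$:

- the left data are unchanged when the right family is resampled;
- the right data are unchanged when the left family is resampled.

The two resampled versions are independent and have the correct marginals. This gives the bound on the lattice. It passes to the limit because total variation is lower semicontinuous under weak convergence. Rotation by $180^\circ$ gives the case $e=1$.

For (B3), take $\theta=\varepsilon\lambda$ in Lemma 8. When $\varepsilon^2d\to\delta$, Taylor expansion gives
$$\Delta(i\theta)-\Delta(0)-i\theta\Delta'(0)\longrightarrow-\lambda^2\delta-i\lambda^3\tau/3.$$
So, for $\lambda^2\delta\le cr^3$, the characteristic function of $k_1(x+\delta)-k_0(x)$ is within $Ce^{-cr^3}$ of that of $\nu_{\delta,\tau}$. The case $d<0$ gives the same statement for $k_0(x+\delta)-k_1(x)$ and $\nu_{\delta,-\tau}$.

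It remains to upgrade this to total variation. By (B2), an increment between the layers over distance $2\delta$ is within $Ce^{-cr^3}$ in total variation of one over distance $\delta$ plus an independent $N(0,2\delta)$ variable. Also
$$\nu_{2\delta,\pm\tau}=\nu_{\delta,\pm\tau}*N(0,2\delta).$$
By Fourier inversion, the densities of the two convolutions differ by at most $C\delta^{-1/2}e^{-cr^3}$. By Lemma 5 and the Schwartz bound on $\nu$, each has absolute mass at most $C/K$ outside $[-K\delta^{1/2},K\delta^{1/2}]$. Taking $K=e^{cr^3/2}$ proves (B3), with an error of the form $Ce^{-cr^3}$.

**(H4).** Let $q$ be the face nearest to $y$ at time $t$. Let $p_k$ be the last face at time $s$ with position at most $y+k$. For $z$ between $p_k$ and $p_{k+1}$,
$$\varepsilon\bar D(z,q)\le\varepsilon\big(\bar h^{\ge p_k}(q)-\bar h(p_k)\big)-\varepsilon\big(\bar h(z)-\bar h(p_k)\big).$$
Apply (7) with $\theta=4\varepsilon$. For small $\varepsilon$, its first bound is at most $Ce^{-15k}$ for all $k\ge1$. So the first term on the right is at most $-3k$, except with probability $Ce^{-3k}$. By Hoeffding's maximal inequality, the second term is at most $k$ for all such $z$, except with probability $e^{-ck^2}$.

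Thus $L_{s,t}(\cdot,y)\le-2k+O(\varepsilon)$ on $[y+k,y+k+1]$, except with probability $Ce^{-ck}$. Summing over $k$, and arguing in the same way on the left, proves (H4).

**(H5).** Apply Lemma 9 with $N$ of order $\sigma\varepsilon^{-3}$. For small $\sigma$, with limiting probability at least $1-C/K^2$,
$$\inf_{|z-x|\le\sigma}L_{s,s+\sigma}(x,z)\ge-CK^2\sigma^{1/3}.$$
Let $\sigma\to0$ and then $K\to\infty$.

**Proof of Lemma 2.** Take homogeneous weights satisfying (1), and write $\kappa=(1-b_1)/(1-b_2)$. Direct computation gives
$$g(u,v)=\frac{(\sqrt{\kappa v}-\sqrt u)^2}{\kappa-1},\qquad\gamma=\frac{\sqrt\kappa\,(\sqrt{\kappa u}-\sqrt v)^2(\sqrt{\kappa v}-\sqrt u)^2}{(\kappa-1)^3\sqrt{uv}}.$$
These are the limit shape and the cube of the Tracy–Widom scale in [BCG]. Our spatial scale is the one for which Bernoulli data converge to $B$. So our normalization agrees with that of (L4), up to a spatial reflection.

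Couple the Bernoulli initial data so that they converge almost surely in $\mathcal C$, and apply (L4) conditionally on them. The stationary heights at times $s$ and $t$ then converge jointly to $(B,B\diamond\mathcal L_{s,t})$.

In [ACH2], time slices are lattice lines rather than diagonals. This moves each observation point by $O(\varepsilon^{-2})$ steps at fixed $\xi$, up to rounding. By Lemma 5, the rescaled heights change by $O(\varepsilon^{1/3})$ in $L^1$. Hence $(B,B\diamond\mathcal L_{s,t})$ is the limit of our pairs $(h_s,h_t)$, modulo constants. It is a Burke pair by the verification of (H3) above, which did not use Theorem B. ∎

This completes the proof of Theorem B. Applying it to the kernels of this section gives the convergence to the directed landscape in Theorem A. The Tracy–Widom statement is the case $(x,s;y,t)=(0,0;0,1)$ with $\varepsilon=(\gamma N)^{-1/3}$. The statement for general initial data follows from Corollary 4 and the second assertion of Theorem B. ∎

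## References

- [ACH1] A. Aggarwal, I. Corwin, M. Hegde, *Scaling limit of the colored ASEP and stochastic six-vertex models*, arXiv:2403.01341.
- [ACH2] A. Aggarwal, I. Corwin, M. Hegde, *KPZ fixed point convergence of the ASEP and stochastic six-vertex models*, arXiv:2412.18117.
- [BCG] A. Borodin, I. Corwin, V. Gorin, *Stochastic six-vertex model*, Duke Math. J. 165 (2016).
- [BKS] M. Balázs, J. Komjáthy, T. Seppäläinen, *Microscopic concavity and fluctuation bounds in a class of deposition processes*, Ann. Inst. H. Poincaré Probab. Statist. 48 (2012).
- [CHH] J. Calvert, A. Hammond, M. Hegde, *Brownian structure in the KPZ fixed point*, Astérisque 441 (2023).
- [DL] H. Drillick, Y. Lin, *Strong law of large numbers for the stochastic six vertex model*, arXiv:2212.09905.
- [DOV] D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. 229 (2022).
- [DZ] D. Dauvergne, L. Zhang, *Characterization of the directed landscape from the KPZ fixed point*, arXiv:2412.13032.
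- [EJS] E. Emrah, C. Janjigian, T. Seppäläinen, *Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique*, Probab. Math. Phys. 4 (2023).
- [LNS] B. Landon, C. Noack, P. Sosoe, *KPZ-type fluctuation exponents for interacting diffusions in equilibrium*, Ann. Probab. 51 (2023).
- [LS] B. Landon, P. Sosoe, *Tail estimates for the stationary stochastic six vertex model and ASEP*, arXiv preprint (2023).
- [MQR] K. Matetski, J. Quastel, D. Remenik, *The KPZ fixed point*, Acta Math. 227 (2021).
- [P] L. Pitt, *Positively correlated normal variables are associated*, Ann. Probab. 10 (1982).
- [QS] J. Quastel, S. Sarkar, *Convergence of exclusion processes and the KPZ equation to the KPZ fixed point*, J. Amer. Math. Soc. 36 (2023).
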